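\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}

\title{Deterministic counting for the antiferromagnetic Potts model\\ near the uniqueness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the partition function of the antiferromagnetic $q$-state Potts model with edge weight $1-t$ on graphs of maximum degree $\Delta$. It is conjectured that this quantity can be approximated in polynomial time whenever $q>t\Delta$, which is the uniqueness condition on the regular tree. We prove this up to a factor $1+o(1)$, with a deterministic algorithm, in two settings. The first is that of arbitrary graphs with $q=o(\Delta)$, which includes every fixed $q$. For even $q$ this matches the known hardness threshold asymptotically. The second is that of graphs with few $4$-cycles, at every temperature. It gives an FPTAS for proper colourings with $(1+\delta)\Delta$ colours on graphs of girth five and large degree, where earlier deterministic algorithms needed about $1.763\Delta$ colours. Strong spatial mixing follows in both settings. The algorithm solves linear programs built from the DLR equations and returns certified upper and lower bounds. Its analysis rests on a local approximate solution of the Poisson equation for the Glauber dynamics.
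\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree $\Delta$, let $q\ge2$, and let $t\in[0,1]$. The antiferromagnetic Potts model is the distribution
\begin{equation}\label{eq:potts}
\mu(x)=\frac1Z\prod_{\{u,v\}\in E}\bigl(1-t\,\one[x_u=x_v]\bigr)\qquad(x\in[q]^V).
\end{equation}
At $t=1$ the partition function $Z$ counts proper $q$-colourings. A fully polynomial-time approximation scheme (FPTAS) is a deterministic algorithm that computes $Z$ within a factor $1+\eps$ in time polynomial in $n/\eps$. As usual, $q$, $t$ and $\Delta$ are treated as constants.

\paragraph{The threshold} On the $\Delta$-regular tree, the uniqueness threshold of the model is $q=t\Delta$ \cite{WXY}. For even $q\ge4$ with $q<t\Delta$, there is no efficient approximation scheme on graphs of maximum degree $\Delta$ unless $\mathrm{NP}=\mathrm{RP}$ \cite{GSV}. A folklore conjecture says that there is one whenever $q>t\Delta$. This is a theorem for $q=2$ \cite{SST}, and it is recorded as open for $q\ge3$ in \cite{WXY}. The proof for $q=2$ reduces a general graph to a tree, and no such reduction is available for more spins.

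\paragraph{Contributions} We measure the density of $4$-cycles in $G$ by
\begin{equation}\label{eq:eta}
\eta(G)=\Delta^{-3}\max_{u\in V}\sum_{z\in V}|N(u)\cap N(z)|^2\in[1/\Delta,1],
\end{equation}
where $N(u)$ is the set of neighbours of $u$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $\theta_0>0$, and for each $\delta\in(0,1]$ a constant $\eta_0(\delta)>0$, with the following property. Suppose that $q\ge(1+\delta)t\Delta$ and that
\[
\text{\rm(a)}\quad t\le\theta_0\delta^6\qquad\text{or}\qquad\text{\rm(b)}\quad\eta(G)\le\eta_0(\delta).
\]
Then there are $C_1,C_2>0$, depending only on $q,t,\Delta,\delta$, such that:
\begin{enumerate}
\item[\rm(i)] For rational $t$ and $\eps\in(0,1)$, a deterministic algorithm computes $Z^-\le Z\le Z^+$ with $Z^+\le(1+\eps)Z^-$ in time $O((n/\eps)^{C_1})$.
\item[\rm(ii)] Strong spatial mixing holds. That is, if $v\in U\subseteq V$ and two boundary conditions on $V\setminus U$ agree within distance $r$ of $v$, then the two laws of $x_v$ are at total variation distance at most $C_1e^{-C_2r}$.
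\end{enumerate}
\end{theorem}

The two cases have the following consequences.
\begin{enumerate}
\item Case (a) assumes nothing about the graph. Taking $\delta=C(q/\Delta)^{1/6}$ with $C=\theta_0^{-1/6}$ gives an FPTAS on \emph{all} graphs of maximum degree $\Delta$ whenever
\[
t\le\Bigl(1-C(q/\Delta)^{1/6}\Bigr)\frac q\Delta .
\]
For each fixed even $q$, the threshold for deterministic approximation is therefore $t=(1+o(1))q/\Delta$ as $\Delta\to\infty$, unless $\mathrm{NP}=\mathrm{RP}$.

\item Case (b) assumes nothing further about the temperature. A graph without $4$-cycles has $\eta(G)\le2/\Delta$. So for large $\Delta$ we obtain an FPTAS for proper colourings with $q\ge(1+\delta)\Delta$ on such graphs, and in particular on graphs of girth five. The same holds for $K_{s,s}$-free graphs with $s$ fixed. Indeed, for the maximizing $u$ in \eqref{eq:eta}, at least $\eta(G)\Delta/2$ vertices have at least $\eta(G)\Delta/2$ neighbours in $N(u)$, so the K\H{o}v\'ari--S\'os--Tur\'an theorem forces $\eta(G)\to0$.
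\end{enumerate}
The theorem does not reach the exact threshold for a fixed $\Delta$, and it does not cover proper colourings of arbitrary graphs.

Our linear programs are adapted from Fawzi and Fawzi \cite{FF}. They bound a Gibbs expectation $\mu(f)$ by a linear program whose constraints say that $(I-P)g$ has mean zero for local functions $g$, where $P$ is the Glauber dynamics. They prove convergence with a certificate, namely a local $g$ for which $f-\mu(f)-(I-P)g$ is small. Their $g$ is built from an assumed mixing bound. Our analysis uses a similar certificate, built one step at a time without such a bound. For a function of a single spin we construct an identity
\begin{equation}\label{eq:idea}
f(x_u)=\sum_{w\in N(u)}f'(x_w)+\sum_z(I-P_z)g_z+h,
\end{equation}
where $P_z$ resamples the spin at $z$. The first sum has smaller total norm than $f$, and the second consists of constraints of the linear program. The remainder $h$ has a small gradient provided certain local statistics are concentrated. That concentration follows from the very estimate we are proving, and continuity in $t$ closes the argument.

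\paragraph{Related work} On general graphs, Chen, Feng, Guo, Zhang and Zou \cite{CFGZZ} give an FPTAS for colourings when $q\ge1.809\Delta$ and $\Delta\ge125$. They also give one under Dobrushin's condition, which for each fixed $q\ge3$ and large $\Delta$ stops a constant factor short of $q=t\Delta$. Shao and Shi \cite{SS} cover all temperatures when $q\ge11\Delta/6$. For colourings of triangle-free graphs, strong spatial mixing \cite{GKM} and an FPTAS \cite{LSS} are known above about $1.763\Delta$. The bound $q\ge\Delta+3$ is reached in \cite{CLMM,CFGZZ} when the girth is large in terms of $\Delta$. Yin and Zhang \cite{YZ} obtain an exponent independent of $\Delta$ for $q\ge(2+\delta)\Delta$, which we do not attempt.

On the randomized side, the Glauber dynamics for colourings mixes rapidly above $(1+1/e)\Delta$ \cite{Yang}, and above $(1+\delta)\Delta$ at girth seven \cite{JMV}. The closest work is that of Chen and Liu \cite{CL}, who prove a spectral gap for $q\ge(1+\delta)t\Delta$ at girth five and large degree. A spectral gap controls correlations in $\ell_2$. On graphs of exponential growth this is weaker than the $\ell_1$ control that our algorithm needs.

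Several ingredients are borrowed. The contraction from $f$ to $f'$ in \eqref{eq:idea} is a version of the weighted $\ell_2$ contraction found for trees by Chen, Liu, Mani and Moitra \cite{CLMM}; see also \cite{BBR,CL}. Concentration of neighbourhood statistics is familiar as local uniformity \cite{Hayes}. Counting by linear programming goes back to Moitra \cite{Moitra}. Section~\ref{sec:lp} adapts the random-order argument of \cite{CLMM,CFGZZ} to the relaxation of \cite{FF}, and is included to keep the paper self-contained. The new estimate is in Section~\ref{sec:cert}.

\paragraph{Notations} We assume $q>t\Delta$ throughout, and write $B_r(u)$ for the ball of radius $r$ around $u$. For $U\subseteq V$ and $x\in[q]^V$, the local Gibbs state $\mu_U^x$ is supported on the configurations that agree with $x$ outside $U$. Its weights are given by the factors of \eqref{eq:potts} for the edges that meet $U$. We set
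\[
(P_UF)(x)=\mu_U^x(F),\qquad P_z=P_{\{z\}},\qquad D_z=I-P_z .
\]
A distribution $\nu$ on $[q]^V$ satisfies the \emph{DLR equations on $U$} if $\nu P_U=\nu$. It then satisfies them on every $U'\subseteq U$, and $P_{U'}$ is the conditional expectation under $\nu$ given the spins outside $U'$. Finally, we put
\begin{equation}\label{eq:pi}
\xi_{z,c}=\one[x_z=c],\qquad a_{z,c}=\prod_{w\in N(z)}(1-t\xi_{w,c}),\qquad\ell_z=\sum_ca_{z,c},\qquad\pi_{z,c}=P_z\xi_{z,c}=\frac{a_{z,c}}{\ell_z}.
\end{equation}

\section{Linear programming relaxation via connected sets}\label{sec:lp}

The relaxation of \cite{FF} uses a distribution on a whole ball, which is too large on a general graph. We use distributions on small connected sets instead. Fix $U\subseteq V$, a boundary condition $x^0$ and a vertex $v\in U$. Let $\cC_k$ be the family of connected sets $S\subseteq V$ with $v\in S$ and $|S|\le k$, and put $S^\circ=\{z\in S\cap U:N(z)\subseteq S\}$. Let $\LP_k$ be the set of families $(\nu_S)_{S\in\cC_k}$ of distributions on $[q]^S$ such that
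\[
\begin{array}{ll}
\nu_S\text{ is a marginal of }\nu_{S'}\text{ whenever }S\subseteq S'&\text{(Consistency)}\\
\nu_S(x_z=x^0_z)=1\text{ for all }z\in S\setminus U&\text{(Boundary)}\\
\nu_S(P_{S^\circ}g)=\nu_S(g)\text{ for all }g:[q]^S\to\RR&\text{(DLR)}.
\end{array}
\]
For $f:[q]\to[0,1]$, let $\LP_k^{\min}(f)$ and $\LP_k^{\max}(f)$ be the extreme values of $\nu_{\{v\}}(f)$ over $\LP_k$. The marginals of $\mu_U^{x^0}$ are feasible, so these two numbers enclose $\mu_U^{x^0}(f(x_v))$ on every graph. Since $|\cC_k|\le(e\Delta)^k$, the programs have size $(q\Delta)^{O(k)}$.

\paragraph{Convergence} The gap between the two bounds is controlled by the following property.

\begin{definition}\label{def:decay}
The model has \emph{decay of total influence} with constants $c_1,c_2>0$ if, for every local Gibbs state $\mu'=\mu_{U'}^x$, every $u\in U'$, every $f:[q]\to[0,1]$ and every $r\ge1$,
\[
\sum_{z\in U':\,\dist(u,z)=r}\ \max_{c,c'}\bigl|\mu'(f(x_u)\mid x_z=c)-\mu'(f(x_u)\mid x_z=c')\bigr|\le c_1e^{-c_2r}.
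\]
The maximum is over colours that have positive probability at $z$.
\end{definition}

\begin{proposition}\label{prop:lp}
Under decay of total influence there is $M=M(c_1,c_2,\Delta)$ such that
\[
\LP_k^{\max}(f)-\LP_k^{\min}(f)\le2\cdot2^{-\lfloor(k-1)/M\rfloor}.
\]
\end{proposition}

\begin{proof}
Choose $R\ge1$ with $c_1e^{-c_2R}(1+R\log\Delta)\le1/2$, and let $M=(\Delta+1)^{R+1}$. Fix $\nu\in\LP_k$. For an assignment $\tau$ of colours to some vertices of $U$, let $\mu^\tau$ be the local Gibbs state on the rest of $U$ with boundary condition $(x^0,\tau)$. Let $\rho_j$ be the largest total variation distance between the laws of $x_u$ under $\nu_S(\cdot\mid\tau)$ and $\mu^\tau$. Here $S$ ranges over $\cC_j$, $\tau$ over partial assignments on $S\cap U$ with $\nu_S(\tau)>0$, and $u$ over the unassigned vertices of $S\cap U$. It suffices to show that $\rho_j\le\rho_{j+M}/2$ when $j+M\le k$.

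Fix such $S,\tau,u$ and a function $f:[q]\to[0,1]$, and let $S'=S\cup B_{R+1}(u)\in\cC_{j+M}$. Draw a configuration from $\nu_{S'}(\cdot\mid\tau)$. Reveal, in an independent uniformly random order, the $m\le\Delta^R$ unassigned vertices of $U$ at distance $R$ from $u$. Call the resulting assignments $\tau=\tau_0,\dots,\tau_m$, and let $Y_i=\mu^{\tau_i}(f(x_u))$. The unassigned vertices of $U\cap B_{R-1}(u)$ lie in $(S')^\circ$, and $(x^0,\tau_m)$ fixes their entire boundary. The DLR constraint therefore gives $\nu_{S'}(f(x_u)\mid\tau_m)=Y_m$, and so
\[
\nu_S(f(x_u)\mid\tau)-\mu^\tau(f(x_u))=\sum_{i=1}^m\EE[Y_i-Y_{i-1}].
\]
Given $\tau_{i-1}$ and the next vertex $z$, the expected increment is
\[
\sum_c\bigl(\nu_{S'}(x_z=c\mid\tau_{i-1})-\mu^{\tau_{i-1}}(x_z=c)\bigr)\,\mu^{\tau_{i-1}}(f(x_u)\mid x_z=c).
\]
Only colours of positive $\mu^{\tau_{i-1}}$-probability occur in this sum. This is clear for $t<1$. For $t=1$, the spin at $z\in(S')^\circ$ avoids the colours of its fixed neighbours, and every other colour is feasible because $q>\Delta$.

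The absolute value of the sum is at most $\rho_{j+M}$ times the term of $z$ in Definition~\ref{def:decay}. As $z$ is uniform among $m-i+1$ vertices, the total is at most
\[
\rho_{j+M}\,c_1e^{-c_2R}\sum_{i=1}^m\frac1{m-i+1}\le\frac{\rho_{j+M}}2.\qedhere
\]
\end{proof}

\section{Decay of influence via local certificates}\label{sec:cert}

In this section $t<1$ until the final proof, so local Gibbs states have full support. Vertices in different components are regarded as being at distance $n$. Put $\gamma=\delta/8$. Let $u\in U\subseteq V$, let $\nu$ satisfy the DLR equations on $U$, and let $\|\cdot\|_\nu$ be the norm of $L^2(\nu)$. We define
\[
\Pi_{U,u}=P_{U\setminus\{u\}}-P_U,\qquad[F]_u=\max_{z\in U}e^{-\gamma\,\dist(u,z)}\|D_zF\|_\nu .
\]
The operator $\Pi_{U,u}$ is the orthogonal projection onto the functions $f$ of $x_u$ and $x_{V\setminus U}$ with $P_Uf=0$. Note that $[F]_z\le e^{\gamma\,\dist(u,z)}[F]_u$. For fixed $G$ and $q$, let $K=K(t)$ be the least constant such that
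\begin{equation}\label{eq:K}
\|\Pi_{U,u}F\|_\nu\le K[F]_u\qquad\text{for all such }U,u,\nu\text{ and all }F:[q]^V\to\RR.
\end{equation}

\begin{theorem}\label{thm:K}
For suitable $\theta_0$ and $\eta_0(\delta)$, the hypotheses of Theorem~\ref{thm:main} imply $K(t)\le K_0$, where $K_0$ depends only on $\delta$.
\end{theorem}

\begin{remark}
In \eqref{eq:K}, $\nu$ ranges over all solutions of the DLR equations, including mixtures of boundary conditions. This lets us apply the inequality after revealing some spins, while the maximum over $z$ stays outside the expectation over those spins.
\end{remark}

We begin with two lemmas about $K$.

\begin{lemma}\label{lem:cont}
The function $K$ is finite and continuous on $[0,1)$, with $K\ge1$ and $K(0)=1$.
\end{lemma}

\begin{proof}
Taking $U=\{u\}$ shows that $K\ge1$. At $t=0$ we have $\Pi_{U,u}=P_{U\setminus\{u\}}D_u$, so $K(0)=1$.

A solution $\nu$ is specified by an arbitrary law $\omega$ of $x_{V\setminus U}$. Fix $U,u,\omega,F$, and let $t$ vary in $[0,t_1]$ with $t_1<1$. Scale $F$ so that its oscillation over the spins in $U$ has mean square $1$ under $\omega$. (If this is impossible, both sides of \eqref{eq:K} vanish.) For each boundary condition, the squared norms of $\Pi_{U,u}F$ and $D_zF$ are quadratic forms in $F$. They are unchanged by adding constants, and their coefficients are smooth in $t$. Hence $\|\Pi_{U,u}F\|_\nu^2$ and $[F]_u^2$ are bounded and Lipschitz in $t$, uniformly in $\omega$ and $F$.

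Any two configurations on $U$ are joined by at most $n$ single-site changes, and their probabilities are bounded below. So $[F]_u^2$ is also bounded below uniformly. The squared ratios in \eqref{eq:K} are thus uniformly bounded and Lipschitz, and so is their supremum. All these bounds may depend on $G$, $q$ and $t_1$.
\end{proof}

\begin{lemma}\label{lem:cov}
Let $\nu$ satisfy the DLR equations on $U$, and suppose that $\|D_zh\|_\nu\le b_z$ for all $z\in U$. Then for every $F$,
\[
\|h-P_Uh\|_\nu^2\le K^2\sum_{z\in U}b_z^2,\qquad|\langle h-P_Uh,F\rangle_\nu|\le K^2\sum_{z\in U}b_z[F]_z .
\]
\end{lemma}

\begin{proof}
List $U$ as $z_1,z_2,\dots$ in nonincreasing order of $b_z$, and let $U_i=\{z_i,z_{i+1},\dots\}$. The projections $\Pi_i=\Pi_{U_i,z_i}$ are mutually orthogonal and sum to $I-P_U$. By \eqref{eq:K} on $U_i$ and the choice of order, $\|\Pi_ih\|_\nu\le Kb_{z_i}$ and $\|\Pi_iF\|_\nu\le K[F]_{z_i}$. Both bounds follow by summing over $i$.
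\end{proof}

\paragraph{The certificate} We fix parameters according to the case of Theorem~\ref{thm:main}:
\[
\text{(a)}\quad A=4,\ \ \zeta=t,\ \ \zeta'=\zeta^{1/2};\qquad\qquad\text{(b)}\quad A=2/\delta,\ \ \zeta=\eta(G),\ \ \zeta'=\zeta^{1/4}.
\]
In both cases
\begin{equation}\label{eq:basic}
q/A\le\ell_z\le q,\qquad\pi_{z,c}\le A/q,\qquad t/q\le\min(1/\Delta,\zeta).
\end{equation}
In case (b) the lower bound comes from $\ell_z\ge q-t\Delta$. In case (a) we take $\theta_0\le1/2$, and the AM--GM inequality gives $\ell_z\ge q(1-t)^{\Delta/q}\ge q(1-t)^{1/t}\ge q/4$.

\begin{proposition}\label{prop:cert}
There is $C_*\ge2$, depending only on $A$, such that the following holds when $q\ge(1+\delta)t\Delta$ and $C_*K\sqrt\zeta\le\delta$. Let $u\in U$, $N=N(u)\cap U$ and $d=|N|$. There are numbers $b_z\ge0$ for $z\in U$, vanishing outside $B_2(u)$, with $\sum_zb_z\le C_*K\zeta'$ and with this property. For every local Gibbs state on $U$, and every $f:[q]\to\RR$ such that $f(x_u)$ has mean $0$ and norm $1$,
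\begin{equation}\label{eq:cert}
f(x_u)=\sum_{w\in N}f'(x_w)+\sum_{z\in N\cup\{u\}}D_zg_z+h,
\end{equation}
where, with all norms taken in that state,
\[
d\sum_{w\in N}\|f'(x_w)\|^2\le\frac1{1+\delta},\qquad\|g_u\|\le1,\qquad\|g_w\|\le\frac{C_*}\Delta\ \ (w\in N),\qquad\|D_zh\|\le b_z\ \ (z\in U).
\]
\end{proposition}

\begin{proof}
Write $\mu$ for the local Gibbs state, and $C$ for constants that depend only on $A$. Since $K\ge1$, taking $C_*$ large ensures $A\zeta\le1/2$. We set $g_u=f(x_u)$. If $d=0$ then $f(x_u)=D_ug_u$, so assume $d\ge1$. Define
\[
\kappa_c=\prod_{w\in N(u)\setminus U}(1-t\xi_{w,c}),\quad X_c=\prod_{w\in N}(1-t\xi_{w,c}),\quad m_c=t\sum_{w\in N}\mu(\xi_{w,c}),\quad L=\mu(\ell_u),\quad\alpha_c=\kappa_cf(c).
\]
Only $X_c$ is random, and $0\le m_c\le A$. A spin in $U$ equals $c$ with probability at most $A/q$ given all the others. Hence $\mu(X_c)\ge(1-At/q)^\Delta\ge e^{-2A}$, and
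\begin{equation}\label{eq:lower}
\mu(\xi_{u,c})=\kappa_c\,\mu(X_c/\ell_u)\ge\kappa_ce^{-2A}/q .
\end{equation}
It follows that $\sum_c\alpha_c^2\le Cq$. Put
\[
\alpha_c^*=1+|\alpha_c|,\qquad\chi_{z,c}=\xi_{z,c}+1/q,\qquad\Xi_{z,c}=\alpha_c^*\chi_{z,c}+\alpha^*_{x_z}/q .
\]
For $z\in U$ we have $P_z\bigl[(\alpha^*_{x_z})^2\bigr]\le C$. Moreover, if the functions $r_c\ge0$ do not depend on $x_z$, then
\begin{equation}\label{eq:tool}
\Bigl\|\sum_cr_c\,\Xi_{z,c}\Bigr\|\le C\max_c\|r_c\| .
\end{equation}
To see this, write the sum as $r_{x_z}\alpha^*_{x_z}+\frac1q\sum_cr_c\alpha_c^*+\alpha^*_{x_z}\frac1q\sum_cr_c$, and integrate the square of each term over $x_z$ first.

Every function below is given by a formula in the indicators $\xi$. For such a formula $h$, let $h^z$ be obtained by \emph{erasing} $z$, that is, by setting $\xi_{z,c}=0$ for all $c$. Let $\nabla_zh=h-h^z$. Since $h^z$ does not depend on $x_z$, we have $\|D_zh\|\le\|\nabla_zh\|$. The product rule is $\nabla_z(\phi\psi)=\phi\nabla_z\psi+\psi^z\nabla_z\phi$. Erasing spins can only increase $\ell_w$, so \eqref{eq:basic} survives erasure. We will take $h=h_1+h_2+h_3$, and $b_z$ will be the sum of our bounds on $\|\nabla_zh_i\|$. None of these bounds depends on $f$ or on the boundary condition.

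\medskip\noindent\emph{Step 1: removing the denominator.} Let $\phi=P_ug_u=\sum_c\alpha_cX_c/\ell_u$ and $\psi=1-\ell_u/L$. Then
\begin{equation}\label{eq:step1}
f(x_u)=D_ug_u+\frac1L\sum_c\alpha_cX_c+h_1,\qquad h_1=\phi\psi .
\end{equation}
The functions $\phi$ and $\psi$ have mean zero, are bounded by $C$, and depend only on the spins in $N$. For $w\in N$ we have $|\nabla_w\phi|\le C(t/q)\alpha^*_{x_w}$ and $|\nabla_w\psi|\le Ct/q$. Lemma~\ref{lem:cov} and \eqref{eq:basic} give
\begin{equation}\label{eq:psi}
\|\phi\|+\|\psi\|\le CK\sqrt\Delta\,t/q\le CK\sqrt\zeta .
\end{equation}
By the product rule, integrating over $x_w$ first in the term $\psi^w\nabla_w\phi$,
\[
\|\nabla_wh_1\|\le C(t/q)\bigl(\|\phi\|+\|\psi^w\|\bigr)\le CK\sqrt\zeta/\Delta .
\]
These bounds sum over $w\in N$ to at most $CK\sqrt\zeta$.

\medskip\noindent\emph{Step 2: linearizing the product.} Let $n_z=|N(u)\cap N(z)|$, so that $\sum_zn_z\le\Delta^2$. For $w\in N$ we introduce a substitute $\sigma_{w,c}$ for $\xi_{w,c}$, and for $z\in U$ a weight $\lambda_z$:
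\begin{itemize}
\item in case (a), $\sigma_{w,c}=\xi_{w,c}$ and $\lambda_z=t\,\one[z\in N]$;
\item in case (b), $\sigma_{w,c}$ is $\pi_{w,c}$ with all the vertices of $N$ erased, and $\lambda_z=tn_z/\Delta$.
\end{itemize}
By \eqref{eq:pi}, $|\nabla_z\pi_{w,c}|\le C(t/q)\chi_{z,c}\one[z\in N(w)]$, and this stays true when other spins are erased. In both cases, therefore,
\begin{equation}\label{eq:lambda}
0\le t\sigma_{w,c}\le A\zeta,\qquad t\sum_{w\in N}|\nabla_z\sigma_{w,c}|\le C\lambda_z\chi_{z,c},\qquad\sum_z\lambda_z\le q,\qquad\sum_z\lambda_z^2\le\zeta q .
\end{equation}
In case (b), erasing the vertices of $N\cap N(w)$ one at a time gives $\mu(|\pi_{w,c}-\sigma_{w,c}|)\le Ctn_w/q^2$. Cauchy--Schwarz gives $\sum_{w\in N}n_w\le\sqrt\zeta\,\Delta^2$, so in that case
\begin{equation}\label{eq:bias}
t\sum_{w\in N}\mu(|\pi_{w,c}-\sigma_{w,c}|)\le C\sqrt\zeta .
\end{equation}
Let $y_c=t\sum_{w\in N}\sigma_{w,c}$. Its mean is $m_c$ in case (a), and is within $C\sqrt\zeta$ of $m_c$ in case (b). Since $\|\nabla_zy_c\|\le C\lambda_z/\sqrt q$, Lemma~\ref{lem:cov} yields
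\begin{equation}\label{eq:conc}
\|y_c-m_c\|\le CK\sqrt\zeta .
\end{equation}

For $v\in\RR^N$ let $\Phi_c(v)=\prod_w(1-v_w)+e^{-m_c}\sum_wv_w$, and set
\[
f'(c)=-\frac tL\,\alpha_ce^{-m_c},\qquad h_2=\frac1L\sum_c\alpha_c\Phi_c(t\sigma_{\cdot,c}),\qquad T=\frac1L\sum_c\alpha_c\bigl(\Phi_c(t\xi_{\cdot,c})-\Phi_c(t\sigma_{\cdot,c})\bigr).
\]
Then
\begin{equation}\label{eq:step2}
\frac1L\sum_c\alpha_cX_c=\sum_{w\in N}f'(x_w)+h_2+T .
\end{equation}
For $v\in[0,A\zeta]^N$ and $y=\sum_wv_w$, the product $\prod_w(1-v_w)$ lies between $e^{-(1+A\zeta)y}$ and $e^{-y}$. Hence
\begin{equation}\label{eq:exp}
\Bigl|\prod_w(1-v_w)-e^{-y}\Bigr|\le A\zeta,\qquad|\partial_w\Phi_c(v)|\le|y-m_c|+2A\zeta .
\end{equation}
The mean value theorem and \eqref{eq:lambda} now give
\[
|\nabla_z\Phi_c(t\sigma_{\cdot,c})|\le C\lambda_z\chi_{z,c}\,r_c,\qquad r_c=|y_c^z-m_c|+\lambda_z+\zeta .
\]
The function $r_c$ does not depend on $x_z$, and $\|r_c\|\le C(K\sqrt\zeta+\lambda_z)$ by \eqref{eq:conc}. So \eqref{eq:tool} gives
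\[
\|\nabla_zh_2\|\le C\,\frac{\lambda_z}q\bigl(K\sqrt\zeta+\lambda_z\bigr).
\]
By \eqref{eq:lambda}, these bounds sum to at most $CK\sqrt\zeta$.

\medskip\noindent\emph{Step 3: the cost of the substitution.} In case (a) we have $T=0$, and we take $g_w=0$ and $h_3=0$. In case (b), order $N$ arbitrarily. Telescoping gives
\begin{equation}\label{eq:tele}
X_c-\prod_{w\in N}(1-t\sigma_{w,c})=-t\sum_{w\in N}(\xi_{w,c}-\sigma_{w,c})Q_{w,c},\qquad Q_{w,c}=\prod_{w'<w}(1-t\sigma_{w',c})\prod_{w'>w}(1-t\xi_{w',c}).
\end{equation}
Because $N$ is erased in $\sigma$, the factor $Q_{w,c}$ does not depend on $x_w$. Let
\[
\beta_{w,c}=\alpha_c(Q_{w,c}-e^{-m_c}),\qquad g_w=-\frac tL\sum_c\beta_{w,c}\xi_{w,c},\qquad H_w=\sum_c\beta_{w,c}(\pi_{w,c}-\sigma_{w,c}).
\]
Then $|\beta_{w,c}|\le|\alpha_c|$, so $\|g_w\|\le C/\Delta$, and
\begin{equation}\label{eq:step3}
T=\sum_{w\in N}D_wg_w+h_3,\qquad h_3=-\frac tL\sum_{w\in N}H_w .
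\end{equation}
The term $h_3$ vanishes if $u$ lies in no triangle. To bound it in general, fix $w$ and factor $a_{w,c}=\hat a_cs_c$, where $s_c=\prod_{z\in N\cap N(w)}(1-t\xi_{z,c})$. Thus $\sigma_{w,c}=\hat a_c/\sum_{c'}\hat a_{c'}$. With $\bar\beta=\sum_c\sigma_{w,c}\beta_{w,c}$ we have $\sum_c\hat a_c(\beta_{w,c}-\bar\beta)=0$, and hence
\[
H_w=\sum_c\pi_{w,c}(\beta_{w,c}-\bar\beta)=\frac1q\sum_c(1-s_c)\Gamma_c,\qquad\Gamma_c=\frac q{\ell_w}\,\hat a_c\,(\bar\beta-\beta_{w,c}).
\]
Put $\lambda_{w,z}=\lambda_z+t\,\one[z\in N]+t\,\one[z\in N(w)]$, so that $\sum_z\lambda_{w,z}\le3q$. The factors of $\Gamma_c$ satisfy $|\bar\beta|\le C$ and
\[
\Bigl|\nabla_z\frac q{\ell_w}\Bigr|\le\frac{C\lambda_{w,z}}q,\quad|\nabla_z\hat a_c|\le\lambda_{w,z}\xi_{z,c},\quad|\nabla_z\beta_{w,c}|\le C\lambda_{w,z}|\alpha_c|\chi_{z,c},\quad|\nabla_z\bar\beta|\le\frac{C\lambda_{w,z}}q\,\alpha^*_{x_z}.
\]
Consequently $|\Gamma_c|\le C\alpha_c^*$ and $|\nabla_z\Gamma_c|\le C\lambda_{w,z}\Xi_{z,c}$. We also have
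\[
\|1-s_c^z\|^2\le\mu(1-s_c)\le An_w/\Delta,\qquad|\nabla_zs_c|\le t\,\xi_{z,c}\one[z\in N\cap N(w)].
\]
The product rule and \eqref{eq:tool} give
\[
\|\nabla_zH_w\|\le C\,\frac{\lambda_{w,z}}q\sqrt{n_w/\Delta}+\frac C\Delta\,\one[z\in N\cap N(w)],
\]
which sums over $z$ to at most $C\sqrt{n_w/\Delta}$. By H\"older's inequality, the resulting bounds on $\|\nabla_zh_3\|$ sum to at most
\[
\frac C\Delta\sum_{w\in N}\sqrt{n_w/\Delta}\le C\Bigl(\Delta^{-3}\sum_{w\in N}n_w^2\Bigr)^{1/4}\le C\zeta^{1/4}.
\]
Equations \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} give \eqref{eq:cert} with the stated bounds on $g_z$ and $h$.

\medskip\noindent\emph{Step 4: contraction.} By \eqref{eq:conc} and \eqref{eq:exp}, the mean of $\prod_w(1-t\sigma_{w,c})$ is within $CK\sqrt\zeta$ of $e^{-m_c}$. The same holds for $\mu(X_c)$. In case (a) the two products coincide. In case (b), take expectations in \eqref{eq:tele}, replace $\xi_{w,c}$ by $\pi_{w,c}$, and use \eqref{eq:bias}. Since $|L/\ell_u-1|\le A|\psi|$ and $e^{-m_c}\ge e^{-A}$, it follows from \eqref{eq:psi} that
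\begin{equation}\label{eq:marg}
L\,\mu(\xi_{u,c})=\kappa_c\,\mu(X_cL/\ell_u)\ge(1-CK\sqrt\zeta)\,\kappa_ce^{-m_c}\ge(1-\delta/6)\,\kappa_ce^{-m_c}
\end{equation}
when $C_*$ is large enough.

We sum this over $c$. We have $e^{-m}\ge(2-m)/e$, $\sum_c\kappa_cm_c\le td$, and $\sum_c\kappa_c\ge q-t(\Delta-d)\ge(1+\delta)td$. Therefore
\begin{equation}\label{eq:L}
eL\ge(1-\delta/6)(1+2\delta)\,td .
\end{equation}
Finally, using $me^{-m}\le1/e$, then \eqref{eq:marg} with $\sum_cf(c)^2\mu(\xi_{u,c})=1$, and then \eqref{eq:L},
\[
d\sum_{w\in N}\|f'(x_w)\|^2=\frac{td}{L^2}\sum_c\alpha_c^2\,m_ce^{-2m_c}\le\frac{td}{eL}\sum_cf(c)^2\,\frac{\kappa_ce^{-m_c}}L\le\frac1{(1-\delta/6)^2(1+2\delta)}\le\frac1{1+\delta}.\qedhere
\]
\end{proof}

\paragraph{Convergence} Pairing the certificate with an arbitrary function bounds $K$ in terms of itself.

\begin{proof}[Proof of Theorem \ref{thm:K}]
Suppose first that $C_*K\sqrt\zeta\le\delta$. Take $U,u,\nu,F$ as in \eqref{eq:K}, and let $f=\Pi_{U,u}F$. For each boundary condition, $f$ is a mean-zero function of $x_u$, to which Proposition~\ref{prop:cert} applies after scaling. This gives an identity \eqref{eq:cert} whose terms also depend on $x_{V\setminus U}$. Square the bounds of the proposition and average over the boundary condition. With Cauchy--Schwarz for the first of them, we get
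\[
\sum_{w\in N}\|f'(x_w)\|_\nu\le\frac{\|f\|_\nu}{\sqrt{1+\delta}},\qquad\|g_u\|_\nu\le\|f\|_\nu,\qquad\|g_w\|_\nu\le\frac{C_*}\Delta\|f\|_\nu,\qquad\|D_zh\|_\nu\le b_z\|f\|_\nu .
\]
Apply $I-P_U$ to \eqref{eq:cert} and take the inner product with $F$. Since $P_Uf=0$, $P_UD_z=0$ and $P_{U\setminus\{w\}}f'(x_w)=f'(x_w)$,
\[
\|f\|_\nu^2=\langle f,F\rangle_\nu=\sum_{w\in N}\langle f'(x_w),\Pi_{U,w}F\rangle_\nu+\sum_{z\in N\cup\{u\}}\langle g_z,D_zF\rangle_\nu+\langle h-P_Uh,F\rangle_\nu .
\]
We bound the first sum by \eqref{eq:K}, the second by the definition of $[F]_u$, and the last term by Lemma~\ref{lem:cov}. This gives
\[
\|f\|_\nu\le\Bigl(\frac{e^\gamma K}{\sqrt{1+\delta}}+1+e^\gamma C_*+e^{2\gamma}C_*K^3\zeta'\Bigr)[F]_u .
\]
Now $e^\gamma/\sqrt{1+\delta}\le e^{-\delta/8}\le1-\delta/10$, and $K$ is the least constant in \eqref{eq:K}. Hence
\begin{equation}\label{eq:self}
K\le\frac{20C_*}\delta\bigl(1+K^3\zeta'\bigr).
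\end{equation}

Let $K_0=40C_*/\delta$. Choose $\theta_0$ and $\eta_0(\delta)$ so that, in the respective case, $(2K_0)^3\zeta'\le1$ and $2C_*K_0\sqrt\zeta\le\delta$. In case (a) the constant $C_*$ is absolute and $\zeta'=\sqrt\zeta\le\sqrt{\theta_0}\,\delta^3$, so $\theta_0$ is absolute too. By \eqref{eq:self}, $K\le2K_0$ then implies $K\le K_0$.

The hypotheses remain true when $t$ is replaced by any $t'\in(0,t]$. So $K(t')$ never lies in $(K_0,2K_0]$. As $K$ is continuous and $K(0)=1$, we conclude that $K(t)\le K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first verify Definition~\ref{def:decay}. Take $\mu',U',u,f,r$ as there, and choose a colour $c_z$ for each $z\in U'$ at distance $r$ from $u$. For $F=\sum_z\pm\xi_{z,c_z}$ we have $\|D_zF\|_{\mu'}\le1$ at these vertices and $D_zF=0$ at all others. For $t<1$, Theorem~\ref{thm:K} with a suitable choice of signs gives
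\[
\sum_{z\in U':\,\dist(u,z)=r}\bigl|\mathrm{Cov}_{\mu'}(f(x_u),\xi_{z,c_z})\bigr|=\langle f(x_u),\Pi_{U',u}F\rangle_{\mu'}\le K_0e^{-\gamma r}.
\]
If the hypotheses hold with $t=1$, then $q>\Delta$ and every local Gibbs state is continuous as $t\uparrow1$. The bound then extends to $t=1$.

By the argument for \eqref{eq:lower}, every positive single-site probability is at least some $p>0$ independent of $G$. One may take $p=(1-t)^\Delta e^{-2A}/q$ for $t<1$, and $p=e^{-2A}/q$ for $t=1$. Choosing $c_z$ to maximize $|\mu'(f(x_u)\mid x_z=c)-\mu'(f(x_u))|$ gives decay of total influence with $c_1=2K_0/p$ and $c_2=\gamma$. So Proposition~\ref{prop:lp} applies.

For (ii), every set in $\cC_{r+1}$ lies in $B_r(v)$. Two boundary conditions that agree on that ball give feasible points of the same program $\LP_{r+1}$, and the claim follows.

For (i), fix the colours of the vertices one at a time. At each vertex, use $\LP_k$ to bound its $q$ marginal probabilities given the colours fixed so far. Increase $k$ until all the gaps are at most $\eps/(4qn)$, which happens at $k=O(\log(n/\eps))$. Then fix the colour with the largest lower bound. That lower bound is at least $1/(2q)$, so the corresponding upper bound exceeds it by a factor of at most $1+\eps/(2n)$. Multiplying the bounds encloses $\mu(x^*)$ within a factor $1+\eps$, where $x^*$ is the final configuration. Since $Z$ is the weight of $x^*$ divided by $\mu(x^*)$, this gives $Z^-$ and $Z^+$. Each program has size $(q\Delta)^{O(k)}=(n/\eps)^{O(1)}$ and rational coefficients of polynomial bit length, so the total time is polynomial in $n/\eps$.
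\end{proof}

\end{document}
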